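\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\MIN}{\operatorname{MIN}}
\newcommand{\MAX}{\operatorname{MAX}}
\newcommand{\cb}{\mathrm{cb}}

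\begin{document}

\title{On the number of operator space structures on a normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
{\em How many operator space structures does a finite dimensional complex normed space carry?}
We show that there is either exactly one, or else a continuum of them that are uniformly separated in the completely bounded Banach--Mazur distance.
The proof rests on the levelwise convergence of the matrix ranges of random matrices.
It follows that the metric space of two dimensional operator spaces is not separable, which settles the case left open by Junge and Pisier.
We also solve Paulsen's problem of finding all the spaces that carry only one structure: in dimension greater than one they form an explicit one parameter family, whose endpoints are the two known examples $\ell_\infty^2$ and $\ell_1^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

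Let $X$ be a complex normed space, and let $M_n(X)$ be the space of $n\times n$ matrices with entries in $X$.
An {\em operator space structure} on $X$ is the sequence of norms on the spaces $M_n(X)$ obtained from a linear isometry of $X$ into some $B(\cH)$.
Operator spaces of the same finite dimension are compared by means of
\[
d_{\cb}(E,F)=\inf\bigl\{\|u\|_{\cb}\|u^{-1}\|_{\cb} : u\colon E\to F \text{ a linear isomorphism}\bigr\},
\]
and $\log d_{\cb}$ is a metric on the set $OS_d$ of complete isometry classes of $d$-dimensional operator spaces.

Two basic problems about these objects have long been solved in every dimension except two.
The first goes back to Paulsen \cite{Pau92}, and asks which normed spaces have only one operator space structure.
It arose in dilation theory: if $X$ has more than one structure, then the analogue of And\^o's theorem fails for the unit ball of $X$.
The spaces $\ell_\infty^2$ and $\ell_1^2$ have a unique structure, and no space of dimension at least three does (see \cite{Pau92} and \cite[Chapter 3]{PisBook}).
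Several classes of two dimensional spaces were ruled out in \cite{BM95,MPV19} (see also \cite{AFJS95}), and the general case is recorded as open in \cite{MPV19}.
The second problem concerns the size of $OS_d$.
Junge and Pisier \cite{JP95} proved that $OS_d$ is not separable for $d\geq3$, and deduced that $B(\ell_2)\otimes B(\ell_2)$ has more than one C*-norm.
They left the case $d=2$ open (see also \cite[Chapter 21]{PisBook}).
The closest recent progress that we know of is the construction by Scherer \cite{Sch26} and Harris \cite{Har26} of three dimensional operator systems that are not exact, in connection with the Smith--Ward problem.

Both problems are contained in a single question: {\em how large is the set of operator space structures on a given normed space?}
Our main results, Theorems \ref{thm:interval}, \ref{thm:arc} and \ref{thm:classification}, answer it for every space of finite dimension at least two.
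For $0<\theta\leq\pi$ let $X_\theta$ be $\bC^2$ with the norm
\begin{equation}\label{eq:Xtheta}
\|(z_1,z_2)\|_\theta=\max_{|t|\leq\theta}\,|z_1+e^{\mathrm{i}t}z_2|,
\end{equation}
so that $X_\pi=\ell_1^2$, and put $X_0=\ell_\infty^2$.
These spaces are pairwise non-isometric, and each of them has exactly one operator space structure.
Every other space carries a continuum of structures whose mutual distances are at least $1+\delta$, for some $\delta>0$ depending on the space (Theorem \ref{thm:dichotomy}).
In particular $OS_2$ is not separable, and in fact no nonempty open subset of it is (Corollary \ref{cor:OS2}).

In Section \ref{sec:separation} we start from the observation of Gerhold and Shalit \cite{GS21} that the matrix ranges of strongly convergent random matrices converge, one level at a time, to the matrix range of the free limit.
At every fixed level a large random tuple therefore looks free, whereas at the level of its own size it does not.
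This produces a sequence of pairs of selfadjoint matrices that are uniformly far from one another (Proposition \ref{prop:sequence}).
In Section \ref{sec:random} we plant these pairs, by a second order perturbation, between any two distinct comparable operator space structures.

The remaining two sections do not use random matrices.
In Section \ref{sec:arc} we treat the spaces $X_\theta$ with the help of a dilation theorem of Choi and Li \cite{CL01}.
In Section \ref{sec:description} we show that on every other two dimensional space, $2\times2$ matrices already distinguish two structures.

\subsection*{Notation and background}

All vector spaces are complex, and inner products are linear in the first variable.
We write $M_{p,q}$ for the $p\times q$ matrices, $\bT$ for the unit circle, $B_X$ for the closed unit ball of $X$, and $L(V)$ for the linear maps on a vector space $V$.
The top and the bottom of the spectrum of a selfadjoint operator are denoted by $\lambda_{\max}$ and $\lambda_{\min}$.
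The $n$th level of the {\em matrix range} of a tuple $a\in B(\cH)^k$ is
\[
\cW_n(a)=\bigl\{(\phi(a_1),\ldots,\phi(a_k)) : \phi\colon B(\cH)\to M_n \text{ unital and completely positive}\bigr\}.
\]

If $b\in M_{p,q}(V)=V\otimes M_{p,q}$ and $A$ is a linear map defined on $V$, we put $A[b]=(A\otimes\id)(b)$.
A {\em structure} on a vector space $V$ is a family of matrix norms $\|b\|_E=\|A[b]\|$ given by an injective linear map $A\colon V\to B(\cH)$.
We write $E\leq F$ if $\|b\|_E\leq\|b\|_F$ for all matrices $b$ over $V$.
Among the operator space structures on a normed space $X$ there are a smallest and a largest, $\MIN(X)$ and $\MAX(X)$, given by
\[
\|b\|_{\MIN}=\sup_{f\in B_{X^*}}\|f[b]\|,\qquad
\|b\|_{\MAX}=\sup\bigl\{\|A[b]\| : A\colon X\to B(\cH),\ \|A\|\leq1\bigr\}.
\]
Thus $X$ has a unique operator space structure if and only if $\MIN(X)=\MAX(X)$.
We shall use Paulsen's formula \cite{Pau96} (see also \cite[Theorem 3.1]{PisBook})
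\begin{equation}\label{eq:paulsen}
\|b\|_{\MAX}=\inf\{r>0 : b=rU^*DW\},
\end{equation}
where $U,W$ range over rectangular scalar contractions and $D$ over diagonal matrices with entries in $B_X$.

A vector in $\cH\otimes\bC^n$ lies in $\cK\otimes\bC^n$ for a subspace $\cK$ of dimension at most $n$.
Hence, for $b\in M_n(V)$ and $A\colon V\to B(\cH)$,
\begin{equation}\label{eq:compress}
\|A[b]\|=\sup\bigl\{\|(U^*A(\cdot)W)[b]\| : U,W\colon\bC^n\to\cH \text{ contractions}\bigr\}.
\end{equation}
The contractions $X\to M_n$ form the unit ball of $M_n(\MIN(X^*))$.
So for finite dimensional $X$, the norms $\|\cdot\|_{\MIN}$ and $\|\cdot\|_{\MAX}$ agree on $M_n(X)$ exactly when $\|A[b]\|\leq\|A\|_{\MIN}\|b\|_{\MIN}$ for all $A\in M_n(X^*)$ and $b\in M_n(X)$.
By symmetry, they agree on $M_n(X)$ if and only if they agree on $M_n(X^*)$.

\section{Separation of random matrix ranges}\label{sec:separation}

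For two pairs $x=(x_1,x_2)$ and $y=(y_1,y_2)$ of selfadjoint operators, acting on possibly different spaces, define
\[
\Delta(x,y)=\lambda_{\min}\Bigl(\sum_{i=1}^2(x_i\otimes I-I\otimes y_i)^2\Bigr).
\]
For matrices we have $\Delta(x,\ol y)=\Delta(y,\ol x)$, where the bar denotes entrywise conjugation.
Moreover $\Delta(x,\ol x)=0$, because $x_i\otimes I-I\otimes\ol{x}_i$ annihilates $\sum_k e_k\otimes e_k$.

We first estimate $\Delta$ in the free model.
Let $\ell_1,\ell_2$ be the creation operators on the full Fock space over $\bC^2$.
They are isometries with orthogonal ranges, and $s_i=\ell_i+\ell_i^*$ defines a free semicircular pair $s=(s_1,s_2)$ \cite{VDN92}.

\begin{lemma}\label{lem:free}
For every pair $y$ of selfadjoint matrices, $\Delta(s,y)\geq(\sqrt2-1)^2>1/6$.
\end{lemma}

\begin{proof}
Put $T_i=s_i\otimes I-I\otimes y_i$ and $K_i=(\ell_i-\ell_i^*)\otimes I$.
Then $K_i^*=-K_i$ and
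\[
\sum_i(T_iK_i-K_iT_i)=2\sum_i(\ell_i^*\ell_i-\ell_i\ell_i^*)\otimes I\geq 2I.
\]
Hence $\sum_i\re\langle K_i\xi,T_i\xi\rangle\geq1$ for every unit vector $\xi$.
Since $\sum\ell_i^*\ell_i=2I$ and $\sum\ell_i\ell_i^*\leq I$, we have $(\sum\|K_i\xi\|^2)^{1/2}\leq\sqrt2+1$.
The Cauchy--Schwarz inequality gives $(\sum\|T_i\xi\|^2)^{1/2}\geq\sqrt2-1$.
\end{proof}

To pass to matrices we need two known results.
Let $G^N=(G_1^N,G_2^N)$ be a pair of independent $N\times N$ GUE matrices, with entries of variance $1/N$.
Haagerup and Thorbj{\o}rnsen \cite{HT05} proved that, almost surely, $\|p(G^N)\|\to\|p(s)\|$ for every noncommutative polynomial $p$.
Gerhold and Shalit \cite[Theorems 2.3 and 3.1]{GS21} proved that if tuples $a^N$ and $a$ satisfy $\|p(a^N)\|\to\|p(a)\|$ for every $*$-polynomial $p$, then $\cW_n(a^N)\to\cW_n(a)$ in the Hausdorff metric for every $n$.

Let us call a pair of selfadjoint matrices of the same size {\em admissible} if both have norm at most $3$.

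\begin{proposition}\label{prop:sequence}
There is a sequence $x^1,x^2,\ldots$ of admissible pairs such that
\[
\Delta\bigl(x^k,\ol{x^k}\bigr)=0 \quad\text{for all } k,\qquad
\Delta\bigl(x^k,\ol{x^l}\bigr)\geq\frac16\quad\text{for all } k\neq l.
\]
\end{proposition}

\begin{proof}
For a selfadjoint pair $x$ write $\tilde x=(x_1,x_2,x_1^2+x_2^2)$.
By the results just quoted, we can fix an outcome for which $\|G_i^N\|\to2$ and $\cW_n(\tilde G^N)\to\cW_n(\tilde s)$ for every $n$.

Let $y$ be a selfadjoint pair of size $n$, and consider the linear pencil
\[
L_y(z)=z_3\otimes I-2z_1\otimes y_1-2z_2\otimes y_2+I\otimes(y_1^2+y_2^2).
\]
If $x$ acts on a space of dimension at least $n$, then
\[
\Delta(x,y)=\lambda_{\min}(L_y(\tilde x))=\inf_{z\in\cW_n(\tilde x)}\lambda_{\min}(L_y(z)).
\]
Indeed, unital completely positive maps preserve lower bounds, and the reverse inequality follows by compressing $\tilde x$ to $n$-dimensional subspaces.
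The function $z\mapsto\lambda_{\min}(L_y(z))$ is Lipschitz, so $\Delta(G^N,y)\to\Delta(s,y)>1/6$.

Having chosen $x^1,\ldots,x^{k-1}$, let $x^k=G^N$, with $N$ so large that $G^N$ is admissible and $\Delta(G^N,\ol{x^l})>1/6$ for all $l<k$.
The case $l>k$ follows from the symmetry of $\Delta$.
\end{proof}

\begin{remark}
Separated sequences of matrix tuples go back to Voiculescu \cite{Voi90}, and they are the basis of \cite{JP95}.
The idea of selecting them from a strongly convergent sequence appears in \cite{HT05}.
The standard way of using such sequences is to form the span of $d$ unitaries.
This gives nothing for $d=2$, since multiplication by $u_1^*$ moves $\operatorname{span}\{u_1,u_2\}$ into a commutative C*-algebra.
\end{remark}

\section{Random operator space structures}\label{sec:random}

Throughout this section $V$ is a vector space of finite dimension $d\geq2$, and $E^-\leq E^+$ are two different structures on $V$.
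We start by choosing a convenient witness of the difference between them.

\begin{lemma}\label{lem:simple}
There exist $p,q\in\bN$, a linear map $A\colon V\to M_{p,q}$ and $b\in M_{p,q}(V)$ such that
\begin{equation}\label{eq:witness}
\|A\colon E^+\to M_{p,q}\|_{\cb}<1,\qquad \|b\|_{E^-}<1,\qquad \|A[b]\|>1,
\end{equation}
and such that the largest eigenvalue of $A[b]^*A[b]$ is simple.
\end{lemma}

\begin{proof}
There is a square matrix $b$ with $\|b\|_{E^-}<1<\|b\|_{E^+}$, so \eqref{eq:witness} has a solution by \eqref{eq:compress}.
Take a solution with $q$ minimal.
Suppose that the top eigenspace of $A[b]^*A[b]$, which is a subspace of $\bC^q\otimes\bC^q$, has dimension at least two.
Every two dimensional space of complex $q\times q$ matrices contains a nonzero singular matrix.
So the eigenspace contains a unit vector of $\cK\otimes\cK'$, for some subspaces $\cK,\cK'\subseteq\bC^q$ of dimension $q-1$.
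Restricting the operators $A(v)$ to $\cK$, and $b$ to $\cK'$, preserves \eqref{eq:witness}.
This contradicts the choice of $q$.
\end{proof}

The next lemma is the second order formula of degenerate perturbation theory (compare \cite[Chapter II]{Kato}).
We include a proof because the error must not depend on the multiplicity.

\begin{lemma}\label{lem:perturb}
Let $T\in M_m$ be selfadjoint, and suppose that its largest eigenvalue equals $1$ and is simple, with unit eigenvector $\zeta$.
Let $R\geq0$ be the inverse of $I-T$ on $\zeta^\perp$, extended by $R\zeta=0$.
For a Hilbert space $\cH$ define $J\colon\cH\to\bC^m\otimes\cH$ by $Jh=\zeta\otimes h$.
Then for selfadjoint operators $W$ on $\bC^m\otimes\cH$,
\[
\lambda_{\max}(T\otimes I+W)=1+\lambda_{\max}\bigl(J^*WJ+J^*W(R\otimes I)WJ\bigr)+O(\|W\|^3)
\]
as $\|W\|\to0$, with constants that depend only on $T$.
\end{lemma}

\begin{proof}
Put $K=J^*WJ+J^*W(R\otimes I)WJ$.
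Let $W\neq0$ be small, let $|\mu|\leq2\|W\|$, and set $Z_\mu=(1+\mu)I-T\otimes I-W$.
The compression of $Z_\mu$ to $\zeta^\perp\otimes\cH$ is positive and invertible, with inverse $R\otimes I+O(\|W\|)$.
The off-diagonal blocks of $Z_\mu$ are those of $-W$.
So the Schur complement of this compression is $\mu I-K+O(\|W\|^3)$.
Consequently, for a suitable $C$, the operator $Z_\mu$ is positive when $\mu=\lambda_{\max}(K)+C\|W\|^3$, and is not positive when $\mu=\lambda_{\max}(K)-C\|W\|^3$.
Both values satisfy $|\mu|\leq2\|W\|$ if $W$ is small enough.
\end{proof}

We can now reproduce the function $\Delta$ in an arbitrarily small neighborhood of the witness.

\begin{proposition}\label{prop:encode}
There are constants $\sigma>1$ and $C>0$ with the following property.
For every sufficiently small $\eps>0$, one can attach to each admissible pair $x$ a matrix valued complete contraction $A_x$ on $E^+$, and a matrix $b_x$ over $V$ with $\|b_x\|_{E^-}\leq1$, in such a way that
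\[
\Bigl|\sigma^{-1}\|A_x[b_y]\|-1+\eps^2\Delta(x,y)\Bigr|\leq C\eps^3
\]
for all admissible pairs $x$ and $y$, of any sizes.
\end{proposition}

\begin{proof}
Let $A$ and $b$ be as in Lemma \ref{lem:simple}, and put $\sigma=\|A[b]\|$.
For $g\in L(V)$ define $T(g)=\sigma^{-1}(A\circ g)[b]$.
Choose unit vectors with $T(\id)\xi=\eta$, and set
\[
\varphi(g)=\langle T(g)\xi,\eta\rangle.
\]
Then $\varphi(g)=\tr(Lg)$ for some $L\in L(V)$ with $\tr L=1$.

We first select the directions of the perturbation.
The symmetric bilinear form
\[
\beta(g,h)=\tfrac12\varphi(gh+hg)=\tfrac12\tr\bigl((Lg+gL)h\bigr)
\]
has the same rank as the map $g\mapsto Lg+gL$.
The eigenvalues of this map are the $d^2$ numbers $\lambda_k+\lambda_l$, where $\lambda_1,\ldots,\lambda_d$ are the eigenvalues of $L$.
Since $\sum_k2\lambda_k=2$ and $\sum_{k\neq l}(\lambda_k+\lambda_l)=2(d-1)\neq0$, at least one of them with $k=l$ and at least two with $k\neq l$ are nonzero.
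Thus $\beta$ has rank at least three.
Now $\beta(\id,\id)=1$, and $\ker\varphi$ is the $\beta$-orthogonal complement of $\id$.
So $\beta$ has rank at least two on $\ker\varphi$, and there exist $g_1,g_2\in\ker\varphi$ with $\beta(g_i,g_j)=\delta_{ij}$.

For an operator $S$ write $\widehat S=\left(\begin{smallmatrix}0&S\\S^*&0\end{smallmatrix}\right)$, so that $\lambda_{\max}(\widehat S)=\|S\|$.
The matrix $\widehat T(\id)$ satisfies the assumptions of Lemma \ref{lem:perturb} with $\zeta=(\eta,\xi)/\sqrt2$, and $\langle\widehat T(g)\zeta,\zeta\rangle=\re\varphi(g)$.
With $R$ as in that lemma, define real-bilinear maps
\[
Q(g,h)=\bigl\langle\widehat T(g)R\,\widehat T(h)\zeta,\zeta\bigr\rangle,\qquad
\Gamma(g,h)=\re\varphi(gh)+2\re Q(g,h).
\]
Note that $Q(h,g)=\ol{Q(g,h)}$ and $Q(g,g)\geq0$.
If $g=t_1g_1+t_2g_2$ with $t_1,t_2$ real, then $\Gamma(g,g)\geq t_1^2+t_2^2$.
Hence $\Gamma$ is nondegenerate on the real span of $g_1$ and $g_2$, and this span contains $h_1,h_2$ such that
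\begin{equation}\label{eq:dualbasis}
\Gamma(g_i,h_j)=2\delta_{ij}.
\end{equation}

For admissible pairs $x,y$ we form the selfadjoint matrices
\[
P(x)=\sum_{i,j}\bigl(Q(g_i,g_j)+\delta_{ij}\bigr)x_ix_j,\qquad
P'(y)=\sum_{i,j}\bigl(Q(h_i,h_j)+\delta_{ij}\bigr)y_iy_j,
\]
and we define
\begin{align*}
A_x(v)&=A(v)\otimes\bigl(I-\eps^2P(x)\bigr)+\eps\sum_iA(g_iv)\otimes x_i,\\
b_y&=b\otimes\bigl(I-\eps^2P'(y)\bigr)+\eps\sum_jh_j[b]\otimes y_j.
\end{align*}
All error terms below are uniform in $x$, $y$ and their sizes.
We have $\|A_x\|_{\cb}\leq\|A\|_{\cb}+O(\eps)$ on $E^+$, and $\|b_y\|_{E^-}\leq\|b\|_{E^-}+O(\eps)$.
By \eqref{eq:witness}, both norms are at most $1$ for small $\eps$.

It remains to compute $\|A_x[b_y]\|$.
Let us abbreviate $x_i\otimes I$ to $x_i$ and $I\otimes y_j$ to $y_j$, so that $x_i$ commutes with $y_j$.
After a permutation of tensor factors, the selfadjoint operator associated with $\sigma^{-1}A_x[b_y]$ becomes $\widehat T(\id)\otimes I+W$, where $W=\eps W_1+\eps^2W_2+O(\eps^3)$ and
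\begin{align*}
W_1&=\sum_i\widehat T(g_i)\otimes x_i+\sum_j\widehat T(h_j)\otimes y_j,\\
W_2&=\sum_{i,j}\widehat T(g_ih_j)\otimes x_iy_j-\widehat T(\id)\otimes\bigl(P(x)+P'(y)\bigr).
\end{align*}
Since $g_i,h_j\in\ker\varphi$, we have $J^*W_1J=0$. Furthermore,
\begin{align*}
J^*W_2J&=\sum_{i,j}\re\varphi(g_ih_j)\,x_iy_j-P(x)-P'(y),\\
J^*W_1(R\otimes I)W_1J&=\sum_{i,j}\Bigl(Q(g_i,g_j)x_ix_j+Q(h_i,h_j)y_iy_j+2\re Q(g_i,h_j)\,x_iy_j\Bigr).
\end{align*}
By \eqref{eq:dualbasis} and the definition of $P$ and $P'$, the sum of these two operators is $-\sum_i(x_i-y_i)^2$.
Lemma \ref{lem:perturb} now gives $\sigma^{-1}\|A_x[b_y]\|=1-\eps^2\Delta(x,y)+O(\eps^3)$.
\end{proof}

\begin{theorem}\label{thm:interval}
Let $E^-\leq E^+$ be different structures on a vector space $V$ with $2\leq\dim V<\infty$.
Then there are $\delta>0$ and a set of continuum many structures $E$, all satisfying $E^-\leq E\leq E^+$, such that $d_{\cb}(E,F)\geq1+\delta$ for any two distinct members $E,F$ of the set.
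\end{theorem}

\begin{proof}
In Proposition \ref{prop:encode}, fix $\eps$ so small that $\alpha=\sigma(1-\eps^2/6+C\eps^3)$ and $\alpha'=\sigma(1-C\eps^3)$ satisfy $1<\alpha<\alpha'$.
Define $\delta>0$ by $(1+\delta)^2=\alpha'/\alpha$.
Let $x^k$ be as in Proposition \ref{prop:sequence}, and put $A_k=A_{x^k}$ and $b_k=b_{\ol{x^k}}$.
Then
\[
\|A_k[b_k]\|\geq\alpha',\qquad \|A_l[b_k]\|\leq\alpha\quad(l\neq k).
\]
For $S\subseteq\bN$, define a structure $E_S$ between $E^-$ and $E^+$ by
\[
\|v\|_{E_S}=\max\Bigl\{\|v\|_{E^-},\ \sup_{l\in S}\|A_l[v]\|\Bigr\}.
\]
If $k\in S'\setminus S$, then $\|b_k\|_{E_S}\leq\alpha$ and $\|b_k\|_{E_{S'}}\geq\alpha'$. Therefore
\begin{equation}\label{eq:idsep}
S'\nsubseteq S\implies\|\id\colon E_S\to E_{S'}\|_{\cb}\geq(1+\delta)^2.
\end{equation}

As in \cite{JP95}, a compactness argument takes care of isomorphisms other than the identity.
We claim that for each $S$ there are only finitely many $S'$ with $d_{\cb}(E_S,E_{S'})<1+\delta$.
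Otherwise there are distinct sets $S_n$ and isomorphisms $u_n\colon E_S\to E_{S_n}$ with $\|u_n\|_{\cb}\leq1$ and $\|u_n^{-1}\|_{\cb}\leq1+\delta$.
The maps $u_n$ and $u_n^{-1}$ are bounded in $L(V)$, so we may assume that $u_n$ converges to an invertible map.
Then
\[
\|\id\colon E_{S_m}\to E_{S_n}\|_{\cb}\leq1+\delta+\|\id-u_nu_m^{-1}\colon E^-\to E^+\|_{\cb}.
\]
The last term tends to $0$ as $m,n\to\infty$, because $L(V)$ is finite dimensional.
By \eqref{eq:idsep}, $S_n=S_m$ for all large $m$ and $n$, a contradiction.

Finally, take a maximal collection of sets $S$ for which the spaces $E_S$ are at mutual distance at least $1+\delta$.
By maximality and the claim, it has the cardinality of the continuum.
\end{proof}

\begin{corollary}\label{cor:OS2}
For every $d\geq2$, no nonempty open subset of $OS_d$ is separable.
In particular, $OS_2$ is not separable.
\end{corollary}

\begin{proof}
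Given $E\in OS_d$ and $t>1$, apply Theorem \ref{thm:interval} to $E^-=E$ and to the structure $E^+$ whose norms are $t\|\cdot\|_E$.
Every structure $F$ between them satisfies $d_{\cb}(E,F)\leq t$.
\end{proof}

\begin{corollary}\label{cor:ranktwo}
The minimal and maximal C*-norms on $B(\ell_2)\otimes B(\ell_2)$ differ on some tensor of the form $a_1\otimes b_1+a_2\otimes b_2$.
\end{corollary}

\begin{proof}
By \cite[Theorem 4.5]{JP95}, every finite dimensional $E\subseteq B(\ell_2)$ satisfies
\[
\inf_{F\subseteq C^*(\bF_\infty)}d_{\cb}(E,F)=\sup_{0\neq t\in E\otimes B(\ell_2)}\frac{\|t\|_{B(\ell_2)\otimes_{\max}B(\ell_2)}}{\|t\|_{B(\ell_2)\otimes_{\min}B(\ell_2)}}.
\]
The two dimensional subspaces of the separable algebra $C^*(\bF_\infty)$ form a separable subset of $OS_2$, as one sees by perturbing a basis.
By Corollary \ref{cor:OS2}, the left hand side exceeds $1$ for some two dimensional $E$.
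\end{proof}

\section{A family of spaces with a unique structure}\label{sec:arc}

Theorem \ref{thm:interval} applies to $E^-=\MIN(X)$ and $E^+=\MAX(X)$ unless these two structures coincide.
In this section we show that they do coincide for the spaces $X_\theta$ of \eqref{eq:Xtheta}.

We need the quadratic case of the known description of matrix polynomials that are positive on a half line (see \cite{DS02}).
Its proof is short enough to include.

\begin{lemma}\label{lem:halfline}
Let $C_0,C_1,C_2\in M_n$ be selfadjoint, and suppose that $a^2C_0+2abC_1+b^2C_2\geq0$ for all real $a,b\geq0$.
Then there is $L\in M_n$ such that
\[
\re L\leq C_1\qquad\text{and}\qquad\begin{pmatrix}C_0&L\\L^*&C_2\end{pmatrix}\geq0.
\]
\end{lemma}

\begin{proof}
The selfadjoint triples for which such an $L$ exists form a convex cone.
The cone is closed, because $\|L\|^2\leq\|C_0\|\|C_2\|$.
It therefore suffices to show that a functional
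\[
(Z_0,Z_1,Z_2)\mapsto\tr(H_0Z_0+2H_1Z_1+H_2Z_2),\qquad H_i=H_i^*,
\]
which is nonnegative on the cone is also nonnegative at $(C_0,C_1,C_2)$.
Nonnegativity on the cone means that $H_1\geq0$ and $\left(\begin{smallmatrix}H_0&H_1\\H_1&H_2\end{smallmatrix}\right)\geq0$.
By adding a small multiple of $I$, we may assume that $H_0$ is invertible.
Let $H_0^{-1/2}H_1H_0^{-1/2}=\sum t_jP_j$ be the spectral decomposition, and put $N_j=H_0^{1/2}P_jH_0^{1/2}\geq0$.
Then $t_j\geq0$ and
\[
H_0=\sum N_j,\qquad H_1=\sum t_jN_j,\qquad H_2\geq H_1H_0^{-1}H_1=\sum t_j^2N_j.
\]
As $C_2\geq0$, the value of the functional is at least $\sum\tr\bigl(N_j(C_0+2t_jC_1+t_j^2C_2)\bigr)\geq0$.
\end{proof}

The second ingredient is the following theorem of Choi and Li \cite{CL01}: if $K\in B(\cH)$ is a contraction and $\re K\leq cI$ for a real number $c$, then $K$ is the compression of a unitary $Z$ on $\cH\oplus\cH$ that satisfies $\re Z\leq cI$.

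\begin{theorem}\label{thm:arc}
For every $\theta\in[0,\pi]$ we have $\MIN(X_\theta)=\MAX(X_\theta)$.
Moreover, $X_\theta^*$ is isometric to $X_{\pi-\theta}$, and the spaces $X_\theta$ are pairwise non-isometric.
\end{theorem}

\begin{proof}
For $\theta=0$ and $\theta=\pi$ the first two assertions are known \cite{Pau92}.
Let $0<\theta<\pi$, and put $c=\cos\theta$ and $\gamma=e^{\mathrm{i}\theta/2}$.
The numbers $u=e^{\mathrm{i}t/2}$ with $|t|\leq\theta$ are exactly the numbers $a\gamma+b\ol\gamma$ with $a,b\geq0$ and $a^2+2cab+b^2=1$.
Also, $|z_1+u^2z_2|=|\ol uz_1+uz_2|$.
In the coordinates $w_1=\ol\gamma z_1+\gamma z_2$ and $w_2=\gamma z_1+\ol\gamma z_2$, the norm of $X_\theta$ is therefore
\begin{equation}\label{eq:newcoord}
\|(w_1,w_2)\|=\max\bigl\{|aw_1+bw_2| : a,b\geq0,\ a^2+2cab+b^2=1\bigr\}.
\end{equation}
In particular, the vectors $(1,\omega)$ with $\omega\in\bT$ and $\re\omega\leq c$ belong to the unit ball.

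In these coordinates, let $F=(F_1,F_2)\in M_n(X_\theta)$ satisfy $\|F\|_{\MIN}\leq1$. Then
\[
(aF_1+bF_2)^*(aF_1+bF_2)\leq(a^2+2cab+b^2)I\qquad\text{for all } a,b\geq0.
\]
Apply Lemma \ref{lem:halfline} with $C_0=I-F_1^*F_1$, $C_1=cI-\re(F_1^*F_2)$ and $C_2=I-F_2^*F_2$.
The matrix $K=L+F_1^*F_2$ satisfies $\re K\leq cI$ and
\begin{equation}\label{eq:gram}
\begin{pmatrix}F_1&F_2\end{pmatrix}^*\begin{pmatrix}F_1&F_2\end{pmatrix}\leq\begin{pmatrix}I&K\\K^*&I\end{pmatrix}.
\end{equation}
In particular $K$ is a contraction.
By the Choi--Li theorem, $K=W^*ZW$ for an isometry $W\colon\bC^n\to\bC^{2n}$ and a unitary $Z=\operatorname{diag}(\omega_j)$ with $\re\omega_j\leq c$.
The right hand side of \eqref{eq:gram} equals $\begin{pmatrix}W&ZW\end{pmatrix}^*\begin{pmatrix}W&ZW\end{pmatrix}$.
Hence there is a contraction $U$ such that $F_1=U^*W$ and $F_2=U^*ZW$.
In other words $F=U^*DW$, where $D$ is the diagonal matrix with entries $(1,\omega_j)\in B_{X_\theta}$.
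By \eqref{eq:paulsen}, $\|F\|_{\MAX}\leq1$.

For $n=1$ the argument shows that the unit ball of \eqref{eq:newcoord} is the absolutely convex hull of $\{(1,\omega):\omega\in\bT,\ \re\omega\leq c\}$.
These $\omega$ form an arc of length $2(\pi-\theta)$, so $X_\theta^*$ is isometric to $X_{\pi-\theta}$.

For the last assertion we return to the coordinates of \eqref{eq:Xtheta}.
For $\theta>0$, the extreme points of $B_{X_\theta^*}$ are the unimodular multiples of the vectors $(1,e^{\mathrm{i}t})$ with $|t|\leq\theta$.
This already distinguishes $X_\theta$ from $X_0$, whose dual ball has two extreme points up to scalars.
If $\theta,\theta'>0$ and $(\lambda,\mu)$ is a row of the matrix of an isometry $X_\theta^*\to X_{\theta'}^*$, then $|\lambda+\mu e^{\mathrm{i}t}|=1$ for $|t|\leq\theta$, and so $\lambda\mu=0$.
Thus the isometry only permutes the coordinates and multiplies them by unimodular scalars.
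The two arcs then have the same length, that is, $\theta=\theta'$.
\end{proof}

\section{Description of all spaces with a unique structure}\label{sec:description}

Our goal in this section is to prove that there are no further examples.
Until the end of the proof of Theorem \ref{thm:classification}, $X$ is two dimensional.

We say that $x\in B_X$ and $f\in B_{X^*}$ {\em touch} if $|f(x)|=1$.
A unit vector $x$ is called {\em regular}, with {\em normal} $f\in X^*$, if $\|f\|=f(x)=1$ and there is $C>0$ such that
\begin{equation}\label{eq:regular}
\|x+h\|\leq1+\re f(h)+C\|h\|^2\qquad\text{for all } h\in X.
\end{equation}
By a {\em normal of $X$} we mean the normal of some regular vector.
Unimodular multiples of normals are normals.

\begin{lemma}\label{lem:regular}
The following statements hold.
\begin{enumerate}[label={\textup{(\roman*)}}]
\item\label{it:dense} The regular vectors are dense in the unit sphere of $X$.
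\item\label{it:exposed} If $x$, $f$ and $C$ are as in \eqref{eq:regular}, then $\|\phi-f\|^2\leq4C(1-\re\phi(x))$ for all $\phi\in B_{X^*}$. In particular, only multiples of $f$ touch $x$.
\item\label{it:midpoint} If $e_1,e_2$ are linearly independent unit vectors and $\|f\|=f(e_1)=f(e_2)=1$, then $(e_1+e_2)/2$ is regular with normal $f$. Consequently, a functional that touches two linearly independent vectors is a normal of $X$ and an extreme point of $B_{X^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Alexandrov's theorem \cite[Section 6.4]{EG92}, a convex function on a finite dimensional space has a second order Taylor expansion at almost every point.
By homogeneity, \eqref{eq:regular} holds for small $h$ on a dense set of unit vectors $x$, and it extends to all $h$ upon enlarging $C$.
This proves \ref{it:dense}.

For $\phi\in B_{X^*}$, \eqref{eq:regular} gives $\re(\phi-f)(h)-C\|h\|^2\leq1-\re\phi(x)$.
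Maximizing over $h$ yields \ref{it:exposed}.

The first part of \ref{it:midpoint} follows from $\|z_1e_1+z_2e_2\|\leq|z_1|+|z_2|$ together with the scalar inequality $|\frac12+h|\leq\frac12+\re h+|h|^2$.
For the second part, adjust the phases of the two vectors, and note that every normal is an exposed point of $B_{X^*}$ by \ref{it:exposed}.
\end{proof}

The next lemma turns the equality of matrix norms into a geometric condition.

\begin{lemma}\label{lem:two}
Suppose that $\|\cdot\|_{\MIN}=\|\cdot\|_{\MAX}$ on $M_2(X^*)$, and let $f,g$ be linearly independent normals of $X$.
Then there are two linearly independent vectors, each of which touches both $f$ and $g$.
\end{lemma}

\begin{proof}
Assume that all the vectors touching both $f$ and $g$, if there are any, are proportional.
After multiplying $g$ by a unimodular scalar, we have $f(z)=g(z)$ for all such vectors $z$.
We will show that the two norms of
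\[
a_\eps=\begin{pmatrix}f&\eps(f-g)\\0&g\end{pmatrix}\in M_2(X^*)
\]
are different for small $\eps>0$.

We begin with $\|a_\eps\|_{\MIN}=\max_{z\in B_X}\|a_\eps(z)\|$.
Fix $\eta>0$ and put $r=1+\eps\eta$.
If $|f(z)-g(z)|\leq\eta$, then clearly $\|a_\eps(z)\|\leq r$.
No point of the compact set $\{z\in B_X:|f(z)-g(z)|\geq\eta\}$ touches both functionals.
So there is $\kappa>0$ such that $\min\{|f(z)|^2,|g(z)|^2\}\leq1-\kappa$ on this set.
For such $z$, and for $\eps$ small in terms of $\eta$ and $\kappa$,
\[
r^2\eps^2|f(z)-g(z)|^2\leq4r^2\eps^2\leq2\eps\eta\kappa\leq\bigl(r^2-|f(z)|^2\bigr)\bigl(r^2-|g(z)|^2\bigr).
\]
This is the usual criterion for a triangular $2\times2$ matrix to have norm at most $r$.
Since $\eta$ was arbitrary,
\begin{equation}\label{eq:minsmall}
\|a_\eps\|_{\MIN}\leq1+o(\eps).
\end{equation}

Next, consider any factorization $a_\eps=rU^*DW$ as in \eqref{eq:paulsen}.
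By adding zero entries to $D$, we may assume that $U$ and $W$ are isometries.
Denote their columns by $u_1,u_2$ and $w_1,w_2$.
Since $f,g$ is a basis of $X^*$, we can write $D=f\otimes S+g\otimes T$ with diagonal scalar matrices $S$ and $T$.
The off-diagonal entries of $a_\eps$ give
\begin{equation}\label{eq:offdiag}
\langle Sw_2,u_1\rangle=\eps/r,\qquad\langle Tw_1,u_2\rangle=0.
\end{equation}

Let $x$ be a regular vector with normal $f$.
Evaluating the entries of $D$ at $x$ produces the contraction $D_x=S+g(x)T$, and $\langle D_xw_1,u_1\rangle=1/r$.
Hence $\rho=1-1/r$ is nonnegative, and
\[
\|w_1-D_x^*u_1\|^2\leq2\rho,\qquad 1-\|D_x^*u_1\|^2\leq2\rho.
\]
Apply Lemma \ref{lem:regular}\ref{it:exposed} to the unimodular multiples of a functional $\phi=sf+tg\in B_{X^*}$.
This gives $|t|^2\leq C_1(1-|\phi(x)|^2)$, with a constant $C_1$ independent of $\phi$.
Thus $T^*T\leq C_1(I-D_xD_x^*)$, and we obtain
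\[
\|Tu_1\|=\|T^*u_1\|=O(\sqrt\rho),\qquad\|w_1-S^*u_1\|=O(\sqrt\rho).
\]
The same argument with a regular vector whose normal is $g$ gives
\[
\|Su_2\|=O(\sqrt\rho),\qquad\|w_2-T^*u_2\|=O(\sqrt\rho).
\]
The constants depend neither on $\eps$ nor on the factorization.
Using \eqref{eq:offdiag}, $\langle w_2,w_1\rangle=0$ and $ST^*=T^*S$, we find that
\[
\frac\eps r=\langle Su_2,Tu_1\rangle-\langle w_2-T^*u_2,\ w_1-S^*u_1\rangle.
\]
So $\eps/r\leq C_2\rho$ for a constant $C_2$, that is, $r\geq1+\eps/C_2$.
By \eqref{eq:paulsen} we get $\|a_\eps\|_{\MAX}\geq1+\eps/C_2$, which contradicts \eqref{eq:minsmall}.
\end{proof}

\begin{theorem}\label{thm:classification}
For a two dimensional complex normed space $X$, the following are equivalent.
\begin{enumerate}[label={\textup{(\roman*)}}]
\item\label{it:unique} $X$ has a unique operator space structure.
\item\label{it:level2} $\|\cdot\|_{\MIN}=\|\cdot\|_{\MAX}$ on $M_2(X)$.
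\item\label{it:isarc} $X$ is isometric to $X_\theta$ for some $\theta\in[0,\pi]$.
\end{enumerate}
\end{theorem}

\begin{proof}
In view of Theorem \ref{thm:arc}, only \ref{it:level2} $\Rightarrow$ \ref{it:isarc} requires proof.
Condition \ref{it:level2} passes to the dual, so Lemma \ref{lem:two} applies to both $X$ and $X^*$.

By Lemma \ref{lem:regular}\ref{it:dense}, the norm of $X$ is the supremum of the moduli of the normals, so there are two linearly independent normals.
By Lemma \ref{lem:two}, there is a basis $e_1,e_2$ of unit vectors that touch both of them.
Write $z=z_1e_1+z_2e_2$, and define
\[
f_\omega(z)=z_1+\omega z_2,\qquad\Omega=\{\omega\in\bT:\|f_\omega\|=1\}.
\]
The functionals that touch both $e_1$ and $e_2$ are the unimodular multiples of the $f_\omega$ with $\omega\in\Omega$.
Thus $\Omega$ is a closed set with at least two points.

Choose distinct $\omega_1,\omega_2\in\Omega$, and let $I_1,I_2$ be the two open arcs that make up $\bT\setminus\{\omega_1,\omega_2\}$.
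The sets
\[
\Lambda_k=\Bigl\{z\in X: z_1z_2\neq0,\ \frac{z_1\ol{z}_2}{|z_1z_2|}\in I_k\Bigr\},\qquad k=1,2,
\]
are open, disjoint and invariant under multiplication by nonzero scalars.
Let $\Sigma$ be the complement of $\Lambda_1\cup\Lambda_2$.
If $z\in\Sigma$, then $|f_{\omega_j}(z)|=|z_1|+|z_2|$ for some $j$, and therefore $\|z\|=|z_1|+|z_2|$.
So a unit vector in $\Sigma$ touches $f_{\omega_1}$ or $f_{\omega_2}$, and it can be an extreme point of $B_X$ only if it is a multiple of $e_1$ or $e_2$.

Call a normal {\em new} if it is not a multiple of $f_{\omega_1}$ or $f_{\omega_2}$.
We claim that if a regular vector $z$ has a new normal $h$, then $z$ lies in one of the sets $\Lambda_k$, and $h$ touches no vector in the other one.
Indeed, by Lemma \ref{lem:regular}\ref{it:exposed} neither $f_{\omega_j}$ touches $z$, so $z\notin\Sigma$.
Suppose that $h(x)=1$ for a unit vector $x$ in the other set.
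The segment from $z$ to $x$ consists of unit vectors, and by connectedness one of its interior points lies in $\Sigma$.
Some $f_{\omega_j}$ touches this point, and by convexity it touches $z$ as well.
This contradiction proves the claim.

\smallskip
{\em Case 1: each of $\Lambda_1,\Lambda_2$ contains a regular vector with a new normal.}
Let $h$ be any new normal, belonging to a regular vector in $\Lambda_k$.
Let $h'$ be a new normal belonging to a regular vector in the other set.
By the claim, $h$ and $h'$ are linearly independent, and a vector that touches both lies in $\Sigma$.
Such a vector is an extreme point of $B_X$, by Lemma \ref{lem:regular}\ref{it:midpoint} applied to $X^*$, so it is a multiple of $e_1$ or $e_2$.
Lemma \ref{lem:two} now forces $h$ to touch both $e_1$ and $e_2$.
Hence every normal is a unimodular multiple of some $f_\omega$ with $\omega\in\Omega$.
It follows that $\Omega$ has more than two points and that
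\begin{equation}\label{eq:Omega}
\|z\|=\max_{\omega\in\Omega}|z_1+\omega z_2|.
\end{equation}
In particular, every extreme point of $B_{X^*}$ is a unimodular multiple of some $f_\omega$ with $\omega\in\Omega$.

Suppose that $\bT\setminus\Omega$ has two different components, with midpoints $m$ and $m'$.
Let $x$ and $x'$ be the normalizations of $me_1+e_2$ and $m'e_1+e_2$.
The quantity $|m+\omega|$ is a strictly decreasing function of the distance between $\omega\in\bT$ and $m$.
So for $\omega\in\Omega$, the functional $f_\omega$ touches $x$ exactly when $\omega$ is one of the two endpoints of the first component, and similarly for $x'$.
By Lemma \ref{lem:regular}\ref{it:midpoint}, the linearly independent vectors $x$ and $x'$ are normals of $X^*$.
By Lemma \ref{lem:two}, two linearly independent functionals touch both of them, and these functionals are extreme points of $B_{X^*}$.
The two components therefore have the same two endpoints.
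Then $\Omega$ has only two points, a contradiction.
Thus $\Omega$ is a nondegenerate arc or all of $\bT$, and \eqref{eq:Omega} shows that $X$ is isometric to some $X_\theta$.

\smallskip
Note that if $\Omega$ has at least four points, then we can arrange to be in Case 1.
Indeed, choose $\omega_1,\omega_2$ so that each $I_k$ contains a point $\omega\in\Omega$.
By Lemma \ref{lem:regular}\ref{it:midpoint}, the vector $(e_1+\ol\omega e_2)/2\in\Lambda_k$ is regular, and its normal $f_\omega$ is new.

\smallskip
{\em Case 2: one of the sets, say $\Lambda_1$, contains no regular vector with a new normal.}
By Lemma \ref{lem:regular}\ref{it:dense}, $\|z\|=\max_j|f_{\omega_j}(z)|$ for all $z\in\Lambda_1$.
Let $m$ be the midpoint of $I_1$.
For $t>0$, the vector $tme_1+e_2$ lies in $\Lambda_1$, and $|f_{\omega_1}|=|f_{\omega_2}|$ at this vector.
So infinitely many pairwise non-proportional vectors touch both $f_{\omega_1}$ and $f_{\omega_2}$.
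Now repeat the construction for $X^*$, with the basis $f_{\omega_1},f_{\omega_2}$ in place of $e_1,e_2$.
The resulting set $\Omega$ is infinite, so Case 1 shows that $X^*$ is isometric to some $X_\theta$.
By Theorem \ref{thm:arc}, $X$ is isometric to $X_{\pi-\theta}$.
\end{proof}

For completeness we also prove the known result in higher dimensions (see \cite{Pau92} and \cite[Chapter 3]{PisBook}).

\begin{lemma}\label{lem:higher}
If $3\leq\dim X<\infty$, then $\MIN(X)\neq\MAX(X)$.
\end{lemma}

\begin{proof}
Let $d=\dim X$.
By John's theorem there is a Euclidean norm with $|v|\leq\|v\|\leq\sqrt d\,|v|$; let $e_1,\ldots,e_d$ be an orthonormal basis for it.
The operator $A(v)\colon\bC^d\to\Lambda^2\bC^d$ given by $w\mapsto v\wedge w$ has norm $|v|$.
So $A$ is a contraction on $X$, and $b=d^{-1/2}\sum e_i\otimes A(e_i)$ satisfies $\|b\|_{\MIN}\leq1$.
The operator $A[b]$ sends the unit vector $d^{-1/2}\sum e_j\otimes e_j$ to $\frac2d\sum_{i<j}(e_i\wedge e_j)\otimes(e_i\wedge e_j)$.
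Hence $\|b\|_{\MAX}\geq\sqrt{2(d-1)/d}>1$.
\end{proof}

Every structure between $\MIN(X)$ and $\MAX(X)$ induces the given norm on $X$.
Theorem \ref{thm:interval}, Theorem \ref{thm:classification} and Lemma \ref{lem:higher} therefore combine into the following answer to the question from the introduction.

\begin{theorem}\label{thm:dichotomy}
Let $X$ be a complex normed space with $2\leq\dim X<\infty$.
If $X$ is isometric to $X_\theta$ for some $\theta\in[0,\pi]$, then $X$ has exactly one operator space structure.
Otherwise there are $\delta>0$ and continuum many operator space structures on $X$, any two of which satisfy $d_{\cb}\geq1+\delta$.
\end{theorem}

\end{document}
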